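\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{que}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\Oo}{\mathcal O}

\title[Moving poles and non-locality of maximality]
{Moving Poles and the Non-locality of Maximal Plurisubharmonic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge2$ we construct a plurisubharmonic function on $\C^n$ which is
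maximal in a neighborhood of each point but is not maximal. This answers a
question of B{\l}ocki in the negative, on every domain of $\C^n$. The function
is a limit of truncated Green-type functions whose poles travel back and forth
between two disjoint compact sets. We also show that the residual function,
which is the local version of the singularity envelope, is not idempotent on the
unit ball of $\C^n$, $n\ge2$. This disproves a conjecture of Rashkovskii, whose
counterpart on compact K\"ahler manifolds was recently proved by
Pang--Sun--Wang--Zhou.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Maximal plurisubharmonic (psh) functions play for the complex Monge--Amp\`ere
operator the role that harmonic functions play for the Laplacian. Bedford and
Taylor \cite{BT76,BT82} proved that a locally bounded psh function $u$ is maximal
exactly when $(dd^cu)^n=0$. The natural domain of definition of the operator was
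determined by Cegrell \cite{Ceg04} and B{\l}ocki \cite{Bl04,Bl06}, and the same
characterization holds there. Outside this domain there is no Monge--Amp\`ere
measure to appeal to, although maximality still makes sense \cite{Sad81,Ceg09}.

On compact K\"ahler manifolds, arbitrary singularities can be treated by means of
non-pluripolar products \cite{BEGZ10} and the relative theory of
Darvas--Di Nezza--Lu \cite{DDL18,DDL21}. In that setting Pang--Sun--Wang--Zhou
\cite{PSWZ26} recently characterized stability in capacity under moving
singularities, and proved that the singularity envelope is always idempotent.
Their arguments compare total masses, which are finite for cohomological reasons.
The present paper is about moving singularities in domains of $\C^n$, where no
such bound exists.

Let $\Omega\subset\C^n$ be open. A function $u\in\PSH(\Omega)$ is \emph{maximal}
if every $v\in\PSH(\Omega)$ with $v\le u$ outside a compact subset of $\Omega$
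satisfies $v\le u$ everywhere. It is \emph{locally maximal} if each point has a
neighborhood on which $u$ is maximal. The two notions agree when $n=1$, and also
on the domain of definition of the Monge--Amp\`ere operator. The general case is
the following problem, which appears in the list of Dinew--Guedj--Zeriahi.

\begin{que}[B{\l}ocki; see {\cite[Question 3]{DGZ16}}]\label{que}
Is every locally maximal plurisubharmonic function maximal?
\end{que}

The answer is negative in every dimension $n\ge2$. Write
$(z,w,z_3,\dots,z_n)$ for the coordinates of $\C^n$, and consider the disjoint
compact sets
\[
E_\pm:=\{z=\pm\tfrac14,\ |w|\le\tfrac18,\ z_3=\dots=z_n=0\}
\]
and the closed polydisc
$D_n:=\{|z|\le4,\ |w|\le1,\ |z_3|\le1,\dots,|z_n|\le1\}$.

\begin{theorem}[Non-locality of maximality]\label{thm:A}
Let $n\ge2$. There exist $u,\tilde u\in\PSH(\C^n)$ such that:
\begin{enumerate}[(i)]
\item $u$ is maximal on $\C^n\setminus E_+$ and on $\C^n\setminus E_-$;
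\item $\tilde u\ge u$ on $\C^n$, $\tilde u=u$ outside $D_n$, and $\tilde u\not\equiv u$.
\end{enumerate}
Consequently, every domain in $\C^n$ carries a plurisubharmonic function which
is locally maximal but not maximal.
\end{theorem}

In particular, no local extension of the Monge--Amp\`ere operator to all psh
functions can vanish precisely on the maximal ones. The theorem also has a
consequence for Bedford's question \cite[Question 1]{DGZ16} about the
Monge--Amp\`ere measures of decreasing approximations: their mass can be confined
to either of two disjoint sets, and yet cannot be removed.

\begin{corollary}\label{cor:A}
Let $u$ be the function constructed for Theorem~\ref{thm:A}, and let
$\Omega\supset D_n$ be a bounded domain.
\begin{enumerate}[(i)]
\item For each sign there are continuous psh functions $u_j^\pm\searrow u$ on
$\Omega$ such that, on any compact subset of $\Omega\setminus E_\pm$, the measure
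$(dd^cu_j^\pm)^n$ vanishes for all large $j$.
\item Every sequence of locally bounded psh functions $u_j\searrow u$ on
$\Omega$ satisfies
\[
\liminf_{j\to\infty}\int_{D_n}(dd^cu_j)^n>0 .
\]
\end{enumerate}
\end{corollary}

Here is the idea of the proof for $n=2$. We work with positive multiples of
$\log\max(|F|,|G|)$, where $F,G$ are holomorphic. Such a function is maximal away
from the common zeros of $F$ and $G$, which we call its poles. Up to a small
correction, the substitution
\[
(F,G)\longmapsto\bigl(F^{N+1},\ FG^N-R^L\bigr),\qquad 1\ll N\ll L,
\]
moves the poles along the curve $\{F=0\}$ to the zeros of $R$. The normalized
potential changes little, except in a very thin tube, where it becomes very
negative. On $\partial D_2$ we absorb this loss in a psh function. The size of
that function is governed by the ratio between the values of $\log|R|$ on
$\partial D_2$ and at the old poles. We make the ratio as small as we wish by first
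replacing the curve with an explicit branched cover. The poles can then shuttle
between $E_+$ and $E_-$ infinitely often at a summable cost. The limit inherits
maximality off $E_+$ from the even terms and off $E_-$ from the odd terms, while
the accumulated cost provides the competitor $\tilde u$.

The use of high powers of holomorphic functions to displace Monge--Amp\`ere mass
goes back to the discontinuity examples of Cegrell \cite{Ceg83} and Lelong
\cite{Lel83}. Towers of branched covers in shrinking tubes come from Wermer
\cite{Wer82}, and were used by Dujardin \cite{Duj10} to build maximal functions
with exotic properties.

We next turn to envelopes. For a negative psh function $u$ on a bounded domain
$\Omega$, Rashkovskii \cite{Ras22} introduced the \emph{residual function}
\[
g_u:=\bigl(\sup\{v\in\PSH(\Omega):\ v\le0,\ v\le u+O(1)\}\bigr)^* .
\]
This is the local version of the singularity envelope $P_\theta[u]$. The identity
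$P_\theta[P_\theta[u]]=P_\theta[u]$ was proved by Darvas--Di Nezza--Lu for
potentials of positive mass (see \cite{DDL18,DDL21}), and in general in
\cite[Theorem 1.2]{PSWZ26}. Its local form is the idempotency conjecture.

\begin{conjecture}[{Rashkovskii \cite{Ras22}; see also \cite{ACLR25}}]\label{conj}
Let $\Omega\subset\C^n$ be a bounded hyperconvex domain. Then $g_{g_u}=g_u$ for
every negative $u\in\PSH(\Omega)$.
\end{conjecture}

It is established in \cite{Ras22,ACLR25} under additional hypotheses on $u$,
formulated mainly in terms of Cegrell classes. We show that it fails in general,
already on the unit ball $\B^n$.

\begin{theorem}\label{thm:B}
Let $n\ge2$. There is a continuous negative psh function $u$ on $\B^n$ such that
$-3\le g_u\le0$ on $\B^n$ and $g_u\le-\log2$ near the origin. In particular
$g_{g_u}\equiv0\not\equiv g_u$, and Conjecture~\ref{conj} is false.
\end{theorem}

Section~\ref{sec:prelim} collects the facts we use about maximal functions and
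proves a division lemma. Section~\ref{sec:move} shows how to move poles at
arbitrarily small cost. Theorem~\ref{thm:A} and Corollary~\ref{cor:A} are proved
in Section~\ref{sec:max}. Theorem~\ref{thm:B} is proved in
Section~\ref{sec:res}, which is independent of the rest.

\section{Preliminaries}\label{sec:prelim}

\subsection{Maximal plurisubharmonic functions}

Let $u\in\PSH(\Omega)$ and let $W\Subset\Omega$ be open. Suppose that $v$ is
upper semicontinuous on $\overline W$, psh on $W$, and $v\le u$ on $\partial W$.
Then
\begin{equation}\label{eq:glue}
\tilde u:=\max(u,v)\ \text{ on }W,\qquad \tilde u:=u\ \text{ on }\Omega\setminus W
\end{equation}
is psh on $\Omega$. Hence $u$ is maximal if and only if $v\le u$ on $W$ for all
such $W$ and $v$; see \cite[\S3.1]{Kli91}.

\begin{theorem}[Bedford--Taylor \cite{BT76,BT82}]\label{thm:BT}
Let $u,v$ be locally bounded psh functions on $\Omega\subset\C^n$.
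\begin{enumerate}[(i)]
\item If $\{u<v\}\Subset\Omega$, then
$\int_{\{u<v\}}(dd^cv)^n\le\int_{\{u<v\}}(dd^cu)^n$.
\item The function $u$ is maximal if and only if $(dd^cu)^n=0$.
\end{enumerate}
\end{theorem}

The following consequence is standard.

\begin{lemma}\label{lem:max}
If $f_1,\dots,f_n\in\Oo(\Omega)$ have no common zero in $\Omega\subset\C^n$, then
$h:=\max_j\log|f_j|$ satisfies $(dd^ch)^n=0$, and so is maximal on $\Omega$.
\end{lemma}

\begin{proof}
Where $f_1\ne0$ we have $h=\log|f_1|+\chi(f_2/f_1,\dots,f_n/f_1)$, with $\chi$
continuous and psh on $\C^{n-1}$. If $\chi$ is replaced by a smooth psh function,
the complex Hessian of the right-hand side has rank at most $n-1$. Now use the
continuity of the Monge--Amp\`ere operator under locally uniform convergence.
\end{proof}

\subsection{Division with bounds}

The point of the next lemma is that the remainder $\rho_L$ is controlled by the
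values of $R$ on $Z$ alone.

\begin{lemma}\label{lem:div}
Let $K\subset\C^2$ be a closed bidisc, and let $F,G$ be holomorphic near $K$. Put
$\Gamma:=\{F=0\}\cap K$, and assume that $Z:=\{G=0\}\cap\Gamma$ is a finite subset
of the interior of $K$. Let $0<a<1$, and let $R$ be holomorphic near $\Gamma$,
with $|R|<1$ on $\Gamma$ and $|R|<a$ on $Z$.

Then there are $b\in(a,1)$, $C>0$ and an open set $V\supset\Gamma$ with the
following property. For every integer $L\ge1$ there are $A_L,\rho_L$ holomorphic
near $K$, and $T_L\in\Oo(V)$, such that
\[
R^L=A_LG+\rho_L+T_LF\quad\text{on }V,
\]
\[
\sup_K|\rho_L|\le Ca^L,\qquad \sup_K|A_L|+\sup_V|T_L|\le Cb^L .
\]
\end{lemma}

\begin{proof}
Choose $b\in(a,1)$ with $|R|<b$ on $\Gamma$. Take an open bidisc $U\supset K$ so
close to $K$ that the following hold:
\begin{itemize}
\item $F,G\in\Oo(U)$, and $Z$ is their common zero set in $U$;
\item $R$ is holomorphic, with $|R|<b$, on an open set $V'\subset U$ containing
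$\{F=0\}\cap U$.
\end{itemize}
Fix an open set $V$ with $\Gamma\subset V\Subset V'$.

The algebra $Q:=\bigoplus_{q\in Z}\Oo_q/(F,G)$ has finite dimension, and the class
of a function in $Q$ depends only on a jet of fixed order at $Z$. Choose
polynomials $e_1,\dots,e_m$ representing a basis of $Q$. Let $\rho_L$ be the linear
combination of the $e_i$ which has the same class as $R^L$. Since $|R|<a$ near
$Z$, the Cauchy inequalities show that its coefficients are $O(a^L)$.

Let $\mathcal I$ be the kernel of $\Oo(V')\to Q$. It is a closed subspace of the
Fr\'echet space $\Oo(V')$. We claim that the continuous linear map
\[
\Oo(U)\times\Oo(V')\longrightarrow\mathcal I,\qquad (A,T)\longmapsto AG+TF,
\]
is onto. Indeed, $f\in\mathcal I$ defines a section over $U$ of the sheaf
$\Oo_U/(F)$, whose support lies in $V'$. This section belongs to the image of the
morphism $\Oo_U\to\Oo_U/(F)$ given by multiplication by $G$. At points of $Z$
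this is the definition of $\mathcal I$, and at the other points of $\{F=0\}$ the
function $G$ is a unit. By Cartan's Theorem~B the section is the image of some
$A\in\Oo(U)$. Then $f-AG$ is divisible by $F$ on $V'$, which proves the claim.

By the open mapping theorem there are a compact set $K'\subset V'$ and a constant
$C'$ such that every $f\in\mathcal I$ has a preimage with
$\sup_K|A|+\sup_V|T|\le C'\sup_{K'}|f|$. Apply this to $f=R^L-\rho_L$, for which
$\sup_{K'}|f|=O(b^L)$.
\end{proof}

\section{Moving poles at small cost}\label{sec:move}

In this section we work in $\C^2$, with coordinates $(z,w)$. Put
\[
D:=\{|z|\le4,\ |w|\le1\},\qquad \Sigma:=\partial D,\qquad
x_0:=(\tfrac14,\tfrac14).
\]
We fix $r\ge5$ and write $K=K_r:=\{|z|\le r,\ |w|\le r\}$.

\subsection{Admissible pairs}

\begin{definition}\label{def:adm}
A pair $(F,G)$ is \emph{admissible on $K$} if:
\begin{enumerate}[(a)]
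\item $F\in\C[z,w]$ is monic in $w$, of degree $d\ge1$ in $w$, and its zeros with
$|z|\le4$ satisfy $|w|<1/8$;
\item $G$ is holomorphic near $K$;
\item the set of \emph{poles} $Z:=\{F=G=0\}\cap K$ is finite and contained in
$\{|z|<1\}$.
\end{enumerate}
Its \emph{potential} is $u:=\frac1d\log\max(|F|,|G|)$.
\end{definition}

The poles lie in the interior of $D$, so $u$ is finite and continuous on
$\Sigma$. Factoring $F(z,\cdot)$ and using (a), we obtain
\begin{equation}\label{eq:F}
|F|\le(9/8)^d\ \text{ on }D,\qquad |F(x_0)|\ge8^{-d},\qquad
\{F=0\}\cap\Sigma\subset\{|z|=4\}.
\end{equation}

\begin{definition}\label{def:succ}
Let $M,\varepsilon>0$, and let $(F,G)$ and $(F',G')$ be admissible on $K$, with
potentials $u$ and $u'$. We call $(F',G')$ an \emph{$(M,\varepsilon)$-successor}
of $(F,G)$ if
\begin{align}
u'&\le\max(u,-M)+\varepsilon&&\text{on }K,\label{eq:up}\\
u'&\ge u+\psi&&\text{on }\Sigma,\label{eq:low}
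\end{align}
for some function $\psi$, psh near $D$, with $\psi\le0$ on $D$ and
$\psi(x_0)\ge-\varepsilon$.
\end{definition}

The first inequality will give a decreasing sequence, and the second will give
the competitor.

\begin{lemma}\label{lem:succ}
\begin{enumerate}[(i)]
\item An $(M,\varepsilon')$-successor of an $(M,\varepsilon)$-successor is an
$(M,\varepsilon+\varepsilon')$-successor.
\item Let $(F,G)$ be admissible on $K$, with $\deg_wF=d$, and let $J\ge1$. Let
$(F_j,G_j)$ be admissible pairs with $\deg_wF_j=Jd$ which converge to $(F^J,G^J)$
uniformly on $K$. Then, for any $M,\varepsilon>0$ and all large $j$, the pair
$(F_j,G_j)$ is an $(M,\varepsilon)$-successor of $(F,G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), add the two functions $\psi$. In (ii), the potentials satisfy
$e^{u_j}\to e^u$ uniformly on $K$. Hence $\max(u_j,-M)\to\max(u,-M)$ uniformly on
$K$, and $u_j\to u$ uniformly on $\Sigma$. Take $\psi=-\varepsilon$.
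\end{proof}

\subsection{Transfer of poles along a curve}

\begin{proposition}\label{prop:move}
Let $(F,G)$ be admissible on $K$, with set of poles $Z$, and put
$\Gamma:=\{F=0\}\cap K$. Let $a,c\in(0,1)$, and let $R$ be holomorphic near
$\Gamma$. Assume that
\begin{equation}\label{eq:R}
|R|<1\ \text{ on }\Gamma,\qquad |R|<a\ \text{ on }Z,\qquad
|R|>a^c\ \text{ on }\Gamma\cap\Sigma,
\end{equation}
and that $Z':=\{R=0\}\cap\Gamma$ is a finite subset of $\{|z|<1\}$.

Then, for every $M>0$, the pair $(F,G)$ has an $(M,7c)$-successor of the form
$(F^{N+1},G')$, whose set of poles is $Z'$. Moreover, for some $L\ge1$, the
function $G'+R^L$ is divisible by $F$ near $\Gamma$.
\end{proposition}

\begin{proof}
Let $d=\deg_wF$, and put $U:=\log\max(|F|,|G|)$, so that the potential of $(F,G)$
is $U/d$. Fix an integer $N\ge1$ such that
\begin{equation}\label{eq:N}
c(N+1)\ge\max\{1,\ \max_\Sigma U\}.
\end{equation}
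The integer $L$ will be taken large. Below, $C$ denotes positive constants which
may depend on all the other data, but not on $L$.

\medskip
\noindent\textbf{Step 1. The new pair.}
Apply Lemma~\ref{lem:div} with $G^N$ in place of $G$. Dropping the index $L$, we
have $R^L=AG^N+\rho+TF$ on $V$, with
\[
|\rho|\le Ca^L\ \text{ and }\ |A|\le Cb^L\ \text{ on }K,
\qquad |T|\le C\ \text{ on }V .
\]
After shrinking $V$ we may assume that $|R|>a^c$ on $V\cap\Sigma$. Define
\begin{equation}\label{eq:G1}
G':=(F-A)G^N-\rho .
\end{equation}
This function is holomorphic near $K$, and
\begin{equation}\label{eq:G2}
G'=-R^L+F\,(G^N+T)\quad\text{on }V .
\end{equation}
Thus $(F^{N+1},G')$ is admissible, its set of poles is $Z'$, and the divisibility
assertion holds. Its potential is $U'/d$, where
\[
U':=\log\max\bigl(|F|,\ |G'|^{1/(N+1)}\bigr).
\]

\medskip
\noindent\textbf{Step 2. The upper bound.}
By \eqref{eq:G1}, we have $|G'|\le e^{(N+1)U}+Cb^L$ on $K$. For large $L$ the last
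term is at most $e^{-(N+1)dM}$. Therefore
\[
U'\le\max(U,-dM)+\frac{\log2}{N+1}\le\max(U,-dM)+c\quad\text{on }K .
\]
Dividing by $d$ gives \eqref{eq:up} with $\varepsilon=7c$.

\medskip
\noindent\textbf{Step 3. A crude lower bound on $\Sigma$.}
On $V\cap\Sigma$, formula \eqref{eq:G2} gives $a^{cL}\le|G'|+C|F|$. On the compact
set $\Sigma\setminus V$, the function $|F|$ is bounded below by a positive
constant. Hence $\max(|F|,|G'|)\ge a^{cL}/C$ on $\Sigma$. Since
$|G'|^{1/(N+1)}\ge\min(1,|G'|)$, it follows that
\begin{equation}\label{eq:crude}
U'\ge cL\log a-C\quad\text{on }\Sigma .
\end{equation}

\medskip
\noindent\textbf{Step 4. The barrier.}
Put $\Lambda:=\log\bigl(2^{-d}|F-A|\bigr)$. As $A\to0$ uniformly on $K$,
\eqref{eq:F} shows that, for large $L$,
\begin{equation}\label{eq:Lambda}
\Lambda\le0\ \text{ on }D,\qquad \Lambda(x_0)\ge-d\log18 .
\end{equation}
We claim that, for large $L$,
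\begin{equation}\label{eq:claim}
U'\ge U+2c\Lambda-c\quad\text{on }\Sigma .
\end{equation}
Where $|F|\ge|G|$ we have $U'\ge\log|F|=U$, and the claim is clear. Consider a
point of $\Sigma$ where $|F|<|G|$. There $|G|=e^U\ge\min_\Sigma e^U>0$, and we
distinguish two cases.

Suppose first that $|F-A|\,|G|^N\ge2|\rho|$. By \eqref{eq:G1},
\[
|G'|\ge\tfrac12|F-A|\,|G|^N\ge e^{\Lambda+NU}.
\]
Using \eqref{eq:N} and $\Lambda\le0$, we get
\[
U'\ge U+\frac{\Lambda-U}{N+1}\ge U+c\Lambda-c\ge U+2c\Lambda-c .
\]

Suppose next that $|F-A|\,|G|^N<2|\rho|$. Then $|F-A|\le Ca^L$, so that
$\Lambda\le L\log a+C$. Together with \eqref{eq:crude}, this yields
\[
U'-U-2c\Lambda\ge cL\log(1/a)-C .
\]
The right-hand side is positive for large $L$. This proves \eqref{eq:claim}.

Finally, set $\psi:=2c\Lambda/d-c$. This function is psh near $D$. By
\eqref{eq:Lambda}, it is negative on $D$ and
$\psi(x_0)\ge-c(2\log18+1)\ge-7c$. Dividing \eqref{eq:claim} by $d$ gives
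\eqref{eq:low}.
\end{proof}

\subsection{A branched cover on which transfers are cheap}

We need to move the poles by a fixed distance, with $c$ arbitrarily small. The
next lemma provides a curve on which this can be done in two transfers.

\begin{lemma}\label{lem:curve}
Let $p\in\{\frac14,-\frac14\}$ and $c\in(0,1)$. For an integer $J\ge2$ put
\[
S:=\{(z,y)\in\C^2:\ |z|\le r,\ \ y^J=(z-p)(z+p-y)\},\qquad
s:=(2r^2)^{1/(J-1)},
\]
\[
R_1:=\frac{s\,(y-2p)}{s^2-2py},\qquad R_2:=\frac{z+p-y}{2r}.
\]
If $J$ is large enough, then $|y|<2$ on $S$, the functions $R_1,R_2$ are
holomorphic near $S$ with $|R_1|,|R_2|<1$ on $S$, and the following hold.
\begin{enumerate}[(i)]
\item The only point of $S$ with $z=p$ is $(p,0)$, and $|R_1(p,0)|<1/2$.
On $S\cap\{|z|=4\}$ we have $|R_1|>(1/2)^c$.
\item The zeros of $R_1$ on $S$ satisfy $|z-p|=2^{-J/2}$ and $|R_2|<2^{-J/2}$.
On $S\cap\{|z|=4\}$ we have $|R_2|>(2^{-J/2})^c$.
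\item The only solution in $\C^2$ of $y^J=(z-p)(z+p-y)$ and $R_2=0$ is $(-p,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s>1$, and $s\to1$ as $J\to\infty$, so we may assume $s\le2$. At a point
of $S$ with $|y|\ge1$,
\[
|y|^J\le(r+1)(r+1+|y|)\le(r+1)(r+2)|y|<2r^2|y| .
\]
Thus $|y|<s$ on $S$. The function $R_1$ is the Blaschke factor of the disc
$\{|y|<s\}$ vanishing at $2p$, so $|R_1|<1$ on $S$. Also
$|R_2|\le(r+3)/(2r)<1$ on $S$.

(i) If $z=p$ then $y=0$, and $|R_1|=1/(2s)<1/2$. If $|z|=4$ then $|y|\ge1$, since
otherwise $|z-p|\,|z+p-y|>1>|y|^J$. For $1\le|y|<s$, the usual lower bound for a
Blaschke factor gives
\[
|R_1|\ge\frac{\frac1s-\frac1{2s}}{1-\frac1{2s^2}}=\frac{s}{2s^2-1}.
\]
This tends to $1$ as $J\to\infty$, so it eventually exceeds $(1/2)^c$.

(ii) If $R_1=0$ then $y=2p$, and the equation of $S$ becomes $(z-p)^2=(2p)^J$.
Hence $|z-p|=2^{-J/2}$ and $|R_2|=2^{-J/2}/(2r)$. If $|z|=4$ then $|z+p-y|>1$, so
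$|R_2|>1/(2r)$. This exceeds $2^{-cJ/2}$ for large $J$.

(iii) If $z+p-y=0$, the equation gives $y=0$, and therefore $z=-p$.
\end{proof}

Let $p\in\{\frac14,-\frac14\}$. We say that $(F,G)$ is a \emph{polynomial pair
over $p$} if $F$ satisfies Definition~\ref{def:adm}(a), $G$ is a polynomial, and
all common zeros of $F$ and $G$ in $\C^2$ lie on the line $\{z=p\}$. These zeros
are finite in number because $F$ is monic in $w$. Such a pair is admissible on
$K_r$ for every $r\ge5$.

\begin{theorem}\label{thm:round}
Let $(F,G)$ be a polynomial pair over $p$, and let $r\ge5$, $M>0$ and
$\varepsilon\in(0,1)$. Then there is a polynomial pair over $-p$ which is an
$(M,\varepsilon)$-successor of $(F,G)$ on $K_r$.
\end{theorem}

\begin{proof}
Put $c:=\varepsilon/16$, and fix $J$ as in Lemma~\ref{lem:curve}. Let $Z$ be the
set of poles of $(F,G)$, and let $d=\deg_wF$.

\medskip
\noindent\textbf{Step 1. Passing to the cover.}
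For $\eta>0$, consider the polynomials
\[
y:=F/\eta,\qquad H:=\eta^J\bigl(y^J-(z-p)(z+p-y)\bigr).
\]
Explicitly,
\[
H=F^J+\eta^{J-1}(z-p)F-\eta^J(z^2-p^2).
\]
So $H$ is monic in $w$ of degree $Jd$, and its coefficients tend to those of $F^J$
as $\eta\to0$. For small $\eta$ it satisfies Definition~\ref{def:adm}(a).

As $\eta\to0$, the common zeros of $H$ and $G$ in $K$ lie in an arbitrarily small
neighborhood of $Z$. They then form a compact analytic subset of the interior of
$K$, hence a finite set. Thus $(H,G^J)$ is admissible for small $\eta$. By
Lemma~\ref{lem:succ}(ii), it is an $(M,c)$-successor of $(F,G)$.

Put $\Gamma:=\{H=0\}\cap K$. The map $(z,w)\mapsto(z,y)$ sends $\Gamma$ into $S$,
and through this map we regard $R_1,R_2$ as holomorphic functions near $\Gamma$.
At the poles of $(H,G^J)$ we have $z\to p$ as $\eta\to0$. Since $|y|<2$ there, the
equation of $S$ forces $y\to0$. By Lemma~\ref{lem:curve}(i), we can therefore fix
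$\eta$ so small that $|R_1|<1/2$ at all these poles.

\medskip
\noindent\textbf{Step 2. The first transfer.}
By \eqref{eq:F}, the set $\Gamma\cap\Sigma$ lies in $\{|z|=4\}$. Hence
\eqref{eq:R} holds for the pair $(H,G^J)$, with $R=R_1$ and $a=1/2$. By
Lemma~\ref{lem:curve}(ii), the zeros of $R_1$ on $\Gamma$ lie over two values of
$z$, both in the unit disc. They are finite in number, as $H$ is monic.

Proposition~\ref{prop:move} gives an $(M,7c)$-successor $(H^{n_1},G_1)$ of
$(H,G^J)$, whose poles are the zeros of $R_1$ on $\Gamma$.

\medskip
\noindent\textbf{Step 3. The second transfer.}
The curve attached to the pair $(H^{n_1},G_1)$ is still $\Gamma$. By
Lemma~\ref{lem:curve}(ii), condition \eqref{eq:R} holds for this pair with $R=R_2$
and $a=2^{-J/2}$. By Lemma~\ref{lem:curve}(iii), the zeros of $R_2$ on $\Gamma$ lie
on $\{z=-p\}$, so they too are finite in number.

Proposition~\ref{prop:move} gives an $(M,7c)$-successor $(H^{n_2},G_2)$ of
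$(H^{n_1},G_1)$, such that $G_2+R_2^L$ is divisible by $H$ near $\Gamma$ for some
$L\ge1$.

\medskip
\noindent\textbf{Step 4. Return to polynomials.}
The function $R_2$ is a polynomial in $(z,w)$. Hence $G_2=-R_2^L+HT$, with $T$
holomorphic near $K$. Replace $T$ by a Taylor polynomial $\widetilde T$ of high
order, and put
\[
G_3:=-R_2^L+H\widetilde T .
\]
The common zeros of $H$ and $G_3$ in $\C^2$ are those of $H$ and $R_2$. By
Lemma~\ref{lem:curve}(iii), they lie on $\{z=-p\}$. So $(H^{n_2},G_3)$ is a
polynomial pair over $-p$. By Lemma~\ref{lem:succ}(ii), it is an $(M,c)$-successor
of $(H^{n_2},G_2)$ when the order is high enough.

The four steps cost $c+7c+7c+c=\varepsilon$ in total, and
Lemma~\ref{lem:succ}(i) completes the proof.
\end{proof}

\section{Non-locality of maximality}\label{sec:max}

We now iterate Theorem~\ref{thm:round}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We keep the notation $D,\Sigma,x_0,K_r$ of Section~\ref{sec:move}.

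\medskip
\noindent\textbf{Step 1. The sequence of pairs.}
Start from $(F_0,G_0):=(w,\ z-\frac14)$, which is a polynomial pair over
$\frac14$. Its potential $\varphi_0=\log\max(|w|,|z-\frac14|)$ satisfies
\begin{equation}\label{eq:start}
\varphi_0\ge0\ \text{ on }\Sigma,\qquad \varphi_0(x_0)=-\log4 .
\end{equation}

Suppose that $(F_k,G_k)$ is a polynomial pair over $(-1)^k/4$, with potential
$\varphi_k$ and set of poles $Z_k$. Choose $M_k\ge k+2$, with $M_k\ge M_{k-1}$ if
$k\ge1$, so large that
\begin{equation}\label{eq:Mk}
\varphi_k>-M_k\quad\text{on }
\Bigl\{x\in K_{k+5}:\ \operatorname{dist}(x,Z_k)\ge\tfrac1{k+1}\Bigr\}.
\end{equation}
By Theorem~\ref{thm:round}, there is a polynomial pair $(F_{k+1},G_{k+1})$ over
$(-1)^{k+1}/4$ such that
\begin{align}
\varphi_{k+1}&\le\max(\varphi_k,-M_k)+2^{-k-2}&&\text{on }K_{k+5},\label{eq:upk}\\
\varphi_{k+1}&\ge\varphi_k+\psi_k&&\text{on }\Sigma.\label{eq:lowk}
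\end{align}
Here $\psi_k$ is psh near $D$, $\psi_k\le0$ on $D$, and
$\psi_k(x_0)\ge-2^{-k-2}$.

\medskip
\noindent\textbf{Step 2. The limit.}
Define continuous psh functions on $\C^n$ by
\[
u_k:=\max\{\varphi_k(z,w),\ \log|z_3|,\dots,\log|z_n|,\ -M_k\}+2^{-k-1}.
\]
For $n=2$ the terms $\log|z_j|$ are absent. By \eqref{eq:upk}, we have
$u_{k+1}\le u_k$ on $K_{k+5}\times\C^{n-2}$. So the sequence is eventually
decreasing on each bounded set. Its limit $u$ is psh on $\C^n$ or identically
$-\infty$.

Put $x_*:=(x_0,0,\dots,0)$. By \eqref{eq:start} and $M_0\ge2$,
\begin{equation}\label{eq:ux}
u(x_*)\le u_0(x_*)=-\log4+\tfrac12<-\tfrac12 .
\end{equation}

\medskip
\noindent\textbf{Step 3. The competitor.}
Set $v:=\sum_{k\ge0}\psi_k(z,w)$ on $D_n$. The partial sums decrease, and
\begin{equation}\label{eq:vx}
v(x_*)\ge-\sum_{k\ge0}2^{-k-2}=-\tfrac12 .
\end{equation}
Hence $v$ is upper semicontinuous and nonpositive on $D_n$, and psh in its
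interior.

We claim that $v\le u$ on $\partial D_n$. If $(z,w)\in\Sigma$, then
\eqref{eq:start} and \eqref{eq:lowk} give
\[
u_k\ge\varphi_k\ge\varphi_0+\sum_{j<k}\psi_j\ge v .
\]
At the other points of $\partial D_n$ we have $|z_j|=1$ for some $j\ge3$, so
$u_k\ge0\ge v$. The claim follows by letting $k\to\infty$.

By \eqref{eq:vx} and the maximum principle, $v$ is not identically $-\infty$ on
$\partial D_n$. Therefore $u\in\PSH(\C^n)$. Define $\tilde u$ by \eqref{eq:glue},
with $W$ the interior of $D_n$. By \eqref{eq:ux} and \eqref{eq:vx}, we have
$\tilde u(x_*)>u(x_*)$. This proves (ii).

\medskip
\noindent\textbf{Step 4. Maximality off $E_+$ and off $E_-$.}
Let $W\Subset\C^n\setminus E_+$ be open. For even $k$ we have
$Z_k\times\{0\}\subset E_+$. By \eqref{eq:Mk} and $M_k\to\infty$, for all large
even $k$ the entry $-M_k$ in the definition of $u_k$ is strictly smaller than the
maximum of the other entries on $\overline W$. With $d_k=\deg_wF_k$, this means
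that, near $\overline W$,
\begin{equation}\label{eq:local}
u_k=\frac1{d_k}\log\max\{|F_k|,|G_k|,|z_3|^{d_k},\dots,|z_n|^{d_k}\}+2^{-k-1},
\end{equation}
and these $n$ holomorphic functions have no common zero there. By
Lemma~\ref{lem:max}, $u_k$ is maximal near $\overline W$.

Now let $h$ be upper semicontinuous on $\overline W$ and psh on $W$, with $h\le u$
on $\partial W$. For large even $k$ we have $h\le u_k$ on $\partial W$, and hence
on $W$. Letting $k\to\infty$ gives $h\le u$ on $W$. So $u$ is maximal on
$\C^n\setminus E_+$. The odd indices show in the same way that $u$ is maximal on
$\C^n\setminus E_-$. This proves (i).

\medskip
\noindent\textbf{Step 5. Arbitrary domains.}
Since $E_+\cap E_-=\emptyset$, the function $u$ is locally maximal on $\C^n$. By
(ii), it is not maximal on any domain containing $D_n$. Every domain in $\C^n$
contains $D_n$ after a translation and a dilation.
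\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:A}]
For (i), take the even terms, respectively the odd terms, of the sequence $(u_k)$
above, starting from a large index. Then use \eqref{eq:local} and
Lemma~\ref{lem:max}.

For (ii), let $u_j\searrow u$ be any sequence as in the statement. Choose $B$ with
$|x|^2<B$ on $\Omega$, and put $q:=\delta(|x|^2-B)<0$. The psh functions
$\tilde u\ge u$ are distinct, so they differ on a set of positive Lebesgue
measure. Hence $\{u<\tilde u+q\}$ has positive measure for small $\delta>0$.

The sets $W_j:=\{u_j<\tilde u+q\}$ are contained in $D_n$ and increase to
$\{u<\tilde u+q\}$. Also $W_j=\{u_j<\max(\tilde u,u_j)+q\}$. By
Theorem~\ref{thm:BT}(i),
\[
\delta^n\int_{W_j}(dd^c|x|^2)^n
\le\int_{W_j}\bigl(dd^c(\max(\tilde u,u_j)+q)\bigr)^n
\le\int_{D_n}(dd^cu_j)^n .
\]
The left-hand side has a positive limit.
\end{proof}

The failure of locality is a phenomenon of singularity types. The following
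elementary observation shows that in any example the competitor must be strictly
less singular than $u$.

\begin{proposition}
Let $u$ be locally maximal on a domain $\Omega\subset\C^n$. Let $v\in\PSH(\Omega)$
coincide with $u$ outside a compact set $E\subset\Omega$. If $v\le u+O(1)$, then
$v\le u$.
\end{proposition}

\begin{proof}
Fix a compact neighborhood $E'\subset\Omega$ of $E$, and let $\delta>0$. Let $t$ be
the least real number such that $v+\delta|\xi|^2\le u+t$ on $E'$.

For $x\in E$, choose a closed ball $\overline B(x,\sigma)\subset E'$ near which $u$
is maximal. The psh function $v+\delta(|\xi|^2-|\xi-x|^2)$ is at most
$u+t-\delta\sigma^2$ on the boundary of this ball, and hence inside it. So
$v+\delta|\xi|^2\le u+t-\delta\sigma^2/2$ near $x$.

By compactness, the inequality defining $t$ holds on $E$ with a smaller constant.
On $E'\setminus E$ it holds with the constant $\delta\max_{E'}|\xi|^2$. Therefore
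$t\le\delta\max_{E'}|\xi|^2$, and we conclude by letting $\delta\to0$.
\end{proof}

\section{Non-idempotence of the residual function}\label{sec:res}

We place deeper and deeper wells near disjoint tori in $\partial\B^n$. Each torus
bounds a holomorphic disc through every point near the origin, which makes $g_u$
negative. The wells escape to the boundary and do not overlap, which keeps $g_u$
bounded.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In this proof the coordinates are $z_1,\dots,z_n$.

\medskip
\noindent\textbf{Step 1. The function $u$.}
Since $n\ge2$, we can choose distinct vectors $\alpha^k\in\mathbb Q^n$, $k\ge1$,
with
\[
\sum_{i=1}^n\alpha_i^k=1,\qquad \alpha_i^k>\frac1{2n},
\]
converging to a limit different from each of them. The tori
$T_k:=\{|z_i|^2=\alpha_i^k,\ 1\le i\le n\}\subset\partial\B^n$ then have pairwise
disjoint open neighborhoods $U_k\subset\{|z|>1-1/k\}$.

For an integer $m_k\ge k$ with $m_k\alpha^k\in\mathbb N^n$, put
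\[
P_k(z):=\prod_{i=1}^n\Bigl(z_i\big/\sqrt{\alpha_i^k}\Bigr)^{m_k\alpha_i^k}.
\]
By the weighted inequality of arithmetic and geometric means, $|P_k|\le1$ on
$\overline{\B^n}$, with equality only on $T_k$. Choose $m_k$ so large that
$|P_k|\le2^{-k-1}$ on $\overline{\B^n}\setminus U_k$. As the $U_k$ are disjoint,
we have $\sum_k|P_k|\le3/2$ on $\B^n$.

Define
\[
h_k:=\max\{\log|1-2P_k|,\,-k\},\qquad u:=\sum_{k\ge1}h_k-3 .
\]
On a compact subset of $\B^n$ we have $|h_k|\le4|P_k|\le2^{1-k}$ for large $k$. So
the series converges locally uniformly, and $u$ is continuous and psh. Since
$h_k\le2|P_k|$, the sum of any subfamily of the $h_k$ is at most $3$. In
particular,
\begin{equation}\label{eq:uhk}
u\le0\qquad\text{and}\qquad u\le h_k\quad\text{for every }k .
\end{equation}

\medskip
\noindent\textbf{Step 2. The lower bound for $g_u$.}
The psh function $v_l:=\sum_{k\ge l}h_k-3$ is nonpositive. It satisfies
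$v_l\le u+l^2$, because $h_k\ge-k$. Hence $g_u\ge v_l$. Letting $l\to\infty$ gives
$g_u\ge-3$.

\medskip
\noindent\textbf{Step 3. The upper bound for $g_u$.}
Let $v\in\PSH(\B^n)$ satisfy $v\le0$ and $v\le u+C$, with $C\ge0$. Fix a point $x$
of the polydisc $\Delta:=\{\max_i|x_i|<1/(2\sqrt n)\}$. Given $k$, put
$a_i:=x_i/\sqrt{\alpha_i^k}$, so that $|a_i|<1/\sqrt2$. Consider the holomorphic
disc
\[
f(\zeta):=\Bigl(\sqrt{\alpha_i^k}\ \frac{\zeta+a_i}{1+\overline{a_i}\zeta}
\Bigr)_{1\le i\le n},\qquad|\zeta|<1 .
\]
It takes values in $\B^n$, and $f(0)=x$. The function $b:=P_k\circ f$ is a finite
Blaschke product with $|b(0)|\le2^{-k/2}$. So is
\[
\beta_k:=\frac{2b-1}{2-b},
\]
and $|\beta_k(0)|\to1/2$ as $k\to\infty$.

We have $|1-2b|\le3|\beta_k|$. By \eqref{eq:uhk}, it follows that
\[
v\circ f\le-k+\log3+C\quad\text{on }\{|\beta_k|\le e^{-k}\}.
\]
On the open set $\{|\zeta|<1,\ |\beta_k|>e^{-k}\}$, the function $\log|\beta_k|$ is
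harmonic, and it tends to $0$ at the unit circle. Since $v\le0$, the maximum
principle gives
\[
v\circ f\le\Bigl(1-\frac{C+\log3}{k}\Bigr)\log|\beta_k|
\]
on this set. Evaluating at $\zeta=0$ and letting $k\to\infty$, we obtain
$v(x)\le-\log2$. As $\Delta$ is open, $g_u\le-\log2$ on $\Delta$.

\medskip
\noindent\textbf{Step 4. Conclusion.}
By Step 2 we have $0\le g_u+3$. So the zero function competes in the definition of
$g_{g_u}$, and $g_{g_u}\equiv0$. By Step 3, $g_u\not\equiv0$.
\end{proof}

\end{document}
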